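\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Universality for multiplicative Brownian motions]{Universality of the Brown measures of free multiplicative Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall and Ho computed the Brown measures of a family $b_{s,\tau}$ of free multiplicative Brownian motions. We prove that these measures are universal, in the same sense as the circular law. Take a product of $m$ independent $N\times N$ matrices, each a perturbation of the identity of size $m^{-1/2}$ whose entries are independent up to correlations between transposed positions. If $N$ and $m$ tend to infinity, at any relative rate, then the eigenvalue distribution of the product converges in probability to the Brown measure of $b_{s,\tau}$. The entries may be real or complex and may be discrete, and they need only have finite variance. Every admissible value of $\tau$ occurs, and the product may start from any bounded matrix with a nonzero limit.

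The result is a special case of an invariance principle for eigenvalues of nonlinear matrix recursions. This principle also gives the limiting eigenvalue distribution for a large class of matrix diffusions, including Brownian motion in $GL(N;\R)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Additive and multiplicative models and universality}

The circular law does not depend on Gaussianity. By the theorem of Tao and Vu \cite{TV}, it holds for every matrix with independent, identically distributed (i.i.d.) entries of finite nonzero variance. Nguyen and O'Rourke \cite{NO} proved a similar statement for the elliptic law, in which the entries in positions $(a,b)$ and $(b,a)$ are correlated. The purpose of this paper is to prove the corresponding theorem for \emph{products} of many random matrices close to the identity.

The candidate limits are known. The eigenvalues of such products were studied in the physics literature in \cite{GJJN}. Biane \cite{Biane} introduced the free multiplicative Brownian motion, and Kemp \cite{Kemp} showed that it is the limit in $\ast$-distribution of Brownian motion in $GL(N;\C)$. Its Brown measure was computed by Driver, Hall, and Kemp \cite{DHK} and, with a unitary initial condition, by Ho and Zhong \cite{HZ}. Hall and Ho \cite{HH} then treated the whole family $b_{s,\tau}$, where $s>0$ and $|\tau-s|\le s$. This family is the multiplicative counterpart of the elliptic ensembles.

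For Brownian motion in $GL(N;\C)$ itself, Brailovskaya, Cook, Kemp, and Parraud \cite{BCKP} proved that the eigenvalue distribution converges to the Brown measure, confirming a conjecture of Biane. Beyond that model, the closest result is the ``lima bean law'' of Driver, Hall, Ho, Kemp, Nemish, Nikitopoulos, and Parraud \cite{Lima}. It concerns products of $m$ steps that are invariant under left and right multiplication by unitary matrices, and it takes the limit $N\to\infty$ before the limit $m\to\infty$. The recent theorems of Han \cite{Han1,Han2} and of Collins, Kitagawa, Miyagawa, Yuan, and Zhong \cite{CKMYZ} on polynomials in random matrices apply to products with a fixed number of factors, under Gaussian or density assumptions.

We assume no invariance, no density, no moment beyond the second, and no relation between $m$ and $N$.

\subsection{Eigenvalues and the Brown measure}

We write $\tr$ both for the normalized trace of matrices and for the trace of a tracial von Neumann algebra. If $a$ is a matrix or an element of such an algebra, $\nu(a)$ denotes the law of $|a|=(a^*a)^{1/2}$. The \textbf{Brown measure} \cite{Brown} of $a$ is
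\[
\mu(a)=\frac1{2\pi}\Delta_\lambda\int_0^\infty\log t\;d\nu(a-\lambda)(t),
\]
with the Laplacian taken in the distributional sense. For a matrix, $\nu(a)$ and $\mu(a)$ are the empirical distributions of the singular values and of the eigenvalues.

Convergence in $\ast$-distribution does not imply convergence of eigenvalues, because the logarithm is unbounded. We use Girko's method in the following form.

\begin{lemma}[{\cite[Lemma 4.3]{BC}}]\label{girko.lem}
Let $A^N$ be random matrices and let $a$ be an element of a tracial von Neumann algebra. Suppose that for almost every $\lambda\in\C$, the measures $\nu(A^N-\lambda)$ converge weakly in probability to $\nu(a-\lambda)$, and the logarithm is uniformly integrable in probability with respect to them. Then $\mu(A^N)\to\mu(a)$ weakly in probability.
\end{lemma}

\subsection{Universality for products}

Our first main result concerns a \emph{noise sequence} $\Xi_1,\dots,\Xi_m$ with correlation $\rho$, as in Definition \ref{noise.def}. The basic example consists of matrices whose entries are i.i.d.\ copies of one real or complex random variable with mean $0$ and variance $1$; here $\rho=0$. Elliptic matrices and complex Wigner matrices are also allowed, and every $\rho$ with $|\rho|\le1$ occurs.

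\begin{theorem}\label{product.thm}
Let $\Xi_1,\dots,\Xi_m$ be a noise sequence with correlation $\rho$, where $m=m(N)$ tends to infinity with $N$. Fix $s>0$ and put $\tau=s(1-\rho)$. Let $X_0=X_0^N$ be deterministic matrices of bounded norm converging in $\ast$-distribution to $x_0\neq0$. Then the empirical eigenvalue distribution of
\begin{equation}\label{product}
X_0\prod_{j=1}^m\left(I+i\sqrt{\frac{s}{mN}}\;\Xi_j-\frac{s-\tau}{2m}I\right)
\end{equation}
converges weakly in probability to the Brown measure of $x_0b_{s,\tau}$, where $x_0$ is freely independent of $b_{s,\tau}$.
\end{theorem}

The factors are ordered from left to right. When $x_0$ is unitary, the limit is the measure $\mu_{s,\tau}$ of \cite{HH}. Thus the explicit density found there, and the push-forward relation between different values of $\tau$, describe the eigenvalues of all the models (\ref{product}) with unitary initial condition.

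\subsection{Nonlinear models}

The product (\ref{product}) solves a recursion of the form
\begin{equation}\label{recursion}
X_j=X_{j-1}+F(X_{j-1})\,Y_j+\frac1mH(X_{j-1}),\qquad Y_j=\frac{\Xi_j}{\sqrt{mN}},
\end{equation}
with $F$ and $H$ linear. Our second main result, Theorem \ref{main.thm}, allows nonlinear Lipschitz coefficients. Under a nondegeneracy condition, it says that the eigenvalues of $X_m$ are distributed according to the Brown measure of the solution of the free stochastic differential equation
\begin{equation}\label{fsde}
dx_r=F(x_r)\,dw_r+H(x_r)\,dr
\end{equation}
at $r=1$. It is therefore a version of Donsker's invariance principle for the eigenvalues of non-normal matrices.

Two consequences follow. The same conclusion holds for real or complex matrix diffusions (Corollary \ref{diffusion.cor}). It also holds for steps with arbitrarily dependent entries, if $m$ is at least a large power of $N$ (Theorem \ref{dependent.thm}).

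\subsection{The method of proof}

We verify the hypotheses of Lemma \ref{girko.lem} in three steps. Section \ref{limit.sec} identifies the limiting singular values of $X_m-\lambda$. Section \ref{count.sec} bounds the number of singular values below a level $\eta$. Section \ref{smallest.sec} bounds the smallest singular value from below by a power of $N$. The last two estimates are uniform in $m$.

The idea of treating a short final stretch of the evolution as an additive perturbation comes from \cite{BCKP}. There the error is controlled in operator norm and the perturbation is Gaussian. Neither feature is available with two moments. We control the error only in Hilbert--Schmidt norm, which suffices for counting when the length of the stretch is tied to $\eta$.

For the smallest singular value, the main difficulty is that we arrive at a matrix $M+\Xi$ with no bound on $\|M\|$. The estimates used for the circular and elliptic laws require such a bound. We prove two estimates that do not, one for a single step and one for a sum of many steps.

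Several tools are borrowed. The counting of singular values by distances between rows is from \cite{TV}, and its adaptation to correlated pairs is from \cite{NO}. Decoupling is from \cite{CTV}, and its use for smallest singular values follows \cite{Nguyen,Vershynin}. The exclusion of nearly sparse vectors follows \cite{RV} and \cite{Odlyzko}. Shifts for which only a positive fraction of the singular values are bounded were considered in \cite{JSS}, for real i.i.d.\ subgaussian entries.

\subsection{Table of notation}
\[
\begin{array}{ll}
\mu(a),\ \nu(a) & \text{Brown measure of }a\text{ and law of }|a|\\
\|a\|,\ \|a\|_2 & \text{operator norm and }\tr[a^*a]^{1/2}\\
\|A\|_{\HS} & \text{Hilbert--Schmidt norm, equal to }\sqrt N\|A\|_2\\
\|A\|_{L^2} & (\E\|A\|_2^2)^{1/2}\\
\cN(A,\eta) & \text{number of singular values of }A\text{ less than }\eta\\
\Xi_j,\ Y_j,\ X_j & \text{noise, increments, and solution in (\ref{recursion})}\\
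x_r & \text{solution of (\ref{fsde})}\\
e_a & \text{standard basis vectors of }\C^N
\end{array}
\]

\section{Set-up and statement of results}

\subsection{The noise}

\begin{definition}\label{noise.def}
For each $N$, let $\Xi_1,\dots,\Xi_m$ be $N\times N$ random matrices with entries $\xi^j_{ab}$. They form a \textbf{noise sequence with correlation} $\rho$ if the following hold.
\begin{enumerate}
\item The pairs $(\xi^j_{ab},\xi^j_{ba})$ with $a<b$ and the entries $\xi^j_{aa}$, for all $j$, are jointly independent and have mean zero.
\item There are constants $\rho,\omega\in\C$, $\omega'\in(-1,1)$, and $\sigma>0$ such that for all $N$, $j$, and $a\ne b$,
\begin{gather*}
\E|\xi^j_{ab}|^2=1,\qquad \E[\xi^j_{ab}\xi^j_{ba}]=\rho,\qquad \E|\xi^j_{aa}|^2=\sigma^2,\\
\E[(\xi^j_{ab})^2]=\omega,\qquad \E[\xi^j_{ab}\overline{\xi^j_{ba}}]=\omega'.
\end{gather*}
\item The variables $|\xi^j_{ab}|^2$, over all $N,j,a,b$, are uniformly integrable.
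\end{enumerate}
A single matrix with these properties is a \textbf{noise matrix}.
\end{definition}

The entries need not be identically distributed. If they are drawn from finitely many fixed laws, Point 3 says only that the variances are finite. Real elliptic matrices give $\rho=\omega'\in(-1,1)$. Complex Wigner matrices whose off-diagonal entries have uncorrelated, nonconstant real and imaginary parts give $\rho=1$. Multiplying $\Xi_j$ by $e^{i\theta}$ multiplies $\rho$ by $e^{2i\theta}$.

\begin{lemma}\label{group.lem}
The matrix $r^{-1/2}(\Xi_{l+1}+\dots+\Xi_{l+r})$ is a noise matrix with the same constants, and Point 3 holds for it uniformly in $l$ and $r$.
\end{lemma}

\begin{proof}
Only Point 3 needs an argument. Write each entry as its centered truncation at level $K$ plus a remainder. The normalized sum of the truncations has fourth moment bounded in terms of $K$. The normalized sum of the remainders has a variance that tends to zero uniformly as $K\to\infty$.
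\end{proof}

\subsection{The free diffusions}

Let $w_r$ be a free elliptic Brownian motion with $\tr[w_r^*w_r]=r$ and $\tr[w_r^2]=\rho r$, freely independent of $x_0$. In the notation of \cite[Section 2.1]{HH}, $w_r=w_{1,1-\rho}(r)$.

\begin{definition}\label{admissible.def}
An \textbf{admissible function} $F$ assigns to each element $x$ of each tracial von Neumann algebra an element $F(x)$ of the same algebra, with the following properties.
\begin{enumerate}
\item There is a constant $L$ such that $\|F(x)-F(y)\|_2\le L\|x-y\|_2$ and $\|F(x)\|\le L(1+\|x\|)$.
\item For each $R$ and $\varepsilon>0$, there is a polynomial $p$ such that $\|F(x)-p(x,x^*)\|\le\varepsilon$ whenever $\|x\|\le R$.
\end{enumerate}
\end{definition}

Examples are $1$, $x$, $x^*$, and $f(x+x^*)$ and $f(|x|)$ for Lipschitz $f$. Linear combinations of admissible functions, and products of bounded ones, are admissible. For admissible $F$ and $H$, equation (\ref{fsde}) has a unique solution that is bounded in norm on $[0,1]$; see Appendix \ref{free.app}.

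\begin{definition}\label{nondeg.def}
The pair $(F,H)$ is \textbf{nondegenerate} if for almost every $\lambda\in\C$ there is $c_\lambda>0$ such that
\begin{equation}\label{nondeg}
\|F(X)^*y\|+\|(X+hH(X)-\lambda)^*y\|\ge c_\lambda\|y\|
\end{equation}
for all $N$, all $X\in M_N(\C)$, all $y\in\C^N$, and all $0\le h\le c_\lambda$.
\end{definition}

This holds for every $H$ if $F(X)F(X)^*$ is bounded below by a positive constant. It also holds if $F(x)=\alpha x$ and $H(x)=\beta x$ with $\alpha\ne0$, since the second term in (\ref{nondeg}) is then at least $|\lambda|\|y\|-(1+h|\beta|)\|X^*y\|$.

\subsection{Main results}

For the rest of the paper, we assume that:
\begin{itemize}
\item $F$ and $H$ are admissible and $(F,H)$ is nondegenerate;
\item $X_0$ is deterministic, has norm bounded in $N$, and converges in $\ast$-distribution to $x_0$;
\item the solution of (\ref{fsde}) satisfies $F(x_1)\ne0$.
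\end{itemize}

\begin{theorem}\label{main.thm}
Let $\Xi_1,\dots,\Xi_m$ be a noise sequence with correlation $\rho$, where $m=m(N)\to\infty$, and define $X_m$ by (\ref{recursion}). Then $\mu(X_m)\to\mu(x_1)$ weakly in probability.
\end{theorem}

\begin{corollary}\label{diffusion.cor}
Let $W$ be a Brownian motion in $M_N(\C)$ such that $\sqrt N\,W(1)$ is a Gaussian noise matrix with correlation $\rho$. Let $X$ solve the It\^o equation $dX=F(X)\,dW+H(X)\,dr$ with $X(0)=X_0$. Then $\mu(X(1))\to\mu(x_1)$ weakly in probability.

In particular, the eigenvalue distribution of Brownian motion in $GL(N;\R)$ at time $s$ converges weakly in probability to the Brown measure of $b_{s,s}$.
\end{corollary}

\begin{theorem}\label{dependent.thm}
For each $K$ there is a constant $C(K)$ with the following property. Let $\Xi_1,\dots,\Xi_m$ be i.i.d.\ random matrices of mean zero with $\|\Xi_j\|_{\HS}\le N^K$. Suppose that, as vectors in $\R^{2N^2}$, they have the covariance of a noise matrix with correlation $\rho$. If $m\ge N^{C(K)}$, then $\mu(X_m)\to\mu(x_1)$ weakly in probability.
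\end{theorem}

For example, Theorem \ref{dependent.thm} applies to products of the elementary matrices $I\pm\sqrt{sN/m}\,e_ae_b^*$, with the sign and the pair $(a,b)$ chosen uniformly at random.

\begin{remark}
The condition $|\omega'|<1$ says that $\xi_{ba}$ is not a multiple of $\xi_{ab}$. It excludes real symmetric and real antisymmetric noise, and we make no claim about those cases. Random initial matrices independent of the noise are covered by conditioning, if the assumptions on $X_0$ hold almost surely.
\end{remark}

Below, $c$ and $C$ denote positive constants. They may depend on $F$, $H$, $\sup_N\|X_0\|$, $\lambda$, and the data in Definition \ref{noise.def}, but not on $N$ or $m$. We always take $N$ large.

\section{The limiting singular values}\label{limit.sec}

\subsection{Mean-square estimates}

In this subsection we use only that the $Y_j$ are independent, have mean zero, and satisfy $\|\E[Y_jY_j^*]\|\le C/m$. The last property holds because $\E[\Xi_j\Xi_j^*]=(N-1+\sigma^2)I$. For independent random matrices $P$ and $Y$, we have
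\begin{equation}\label{isometry}
\|PY\|_{L^2}^2\le\|\E[YY^*]\|\,\|P\|_{L^2}^2.
\end{equation}

\begin{lemma}\label{window.lem}
We have $\|X_j\|_{L^2}\le C$ and $\|X_j-X_l\|_{L^2}^2\le C|j-l|/m$. Furthermore, let $\delta=r/m$ and $S=Y_{l+1}+\dots+Y_{l+r}$. Then
\begin{equation}\label{window}
X_{l+r}=X_l+F(X_l)S+\delta H(X_l)+R'+R'',
\end{equation}
where $R'$ has conditional mean zero given $Y_1,\dots,Y_l$, and
\[
\|R'\|_{L^2}\le C\delta,\qquad\|R''\|_{L^2}\le C\delta^{3/2}.
\]
If $r=1$, then $R'=R''=0$.
\end{lemma}

\begin{proof}
The terms $F(X_{j-1})Y_j$ are martingale differences, so they are orthogonal in $L^2$. By (\ref{isometry}),
\[
\|X_j\|_{L^2}^2\le C+\frac Cm\sum_{i<j}\|X_i\|_{L^2}^2 .
\]
Gronwall's inequality gives the first bound, and the same computation then gives the second. The remainders are
\[
R'=\sum_{j=l+1}^{l+r}\big(F(X_{j-1})-F(X_l)\big)Y_j,\qquad
R''=\frac1m\sum_{j=l+1}^{l+r}\big(H(X_{j-1})-H(X_l)\big).
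\]
Each difference in parentheses has $L^2$ norm at most $C\sqrt\delta$. We use orthogonality for $R'$ and the triangle inequality for $R''$.
\end{proof}

We next compare (\ref{recursion}) with a recursion having $q\le m$ steps. Put $j_l=\lfloor lm/q\rfloor$, and let $S_l$ be the sum of the $Y_j$ over the block $j_{l-1}<j\le j_l$. Suppose that to each block we attach a mean-zero random matrix $\Gamma_l$ with $\|\E[\Gamma_l\Gamma_l^*]\|\le C/q$, in such a way that the blocks, together with their attached matrices, remain independent. Define $Z_0=X_0$ and
\begin{equation}\label{coarse}
Z_l=Z_{l-1}+F(Z_{l-1})\Gamma_l+\frac1qH(Z_{l-1}).
\end{equation}

\begin{lemma}\label{compare.lem}
Let $\varepsilon^2=\max_l\|\E[(S_l-\Gamma_l)(S_l-\Gamma_l)^*]\|$. Then, with $C$ independent of $q$,
\[
\|X_m-Z_q\|_{L^2}^2\le C\left(\frac1q+q\varepsilon^2+\frac{q^2}{m^2}\right).
\]
\end{lemma}

\begin{proof}
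Put $D_l=X_{j_l}-Z_l$ and $\delta_l=(j_l-j_{l-1})/m$, and abbreviate $X=X_{j_{l-1}}$ and $Z=Z_{l-1}$. By (\ref{window}), $D_l-D_{l-1}=U_l+V_l$, where
\begin{align*}
U_l&=(F(X)-F(Z))\Gamma_l+F(X)(S_l-\Gamma_l)+R'_l,\\
V_l&=q^{-1}(H(X)-H(Z))+(\delta_l-q^{-1})H(X)+R''_l .
\end{align*}
The $U_l$ are martingale differences, and
\begin{align*}
\|U_l\|_{L^2}^2&\le C\big(q^{-1}\|D_{l-1}\|_{L^2}^2+\varepsilon^2+q^{-2}\big),\\
\|V_l\|_{L^2}^2&\le C\big(q^{-2}\|D_{l-1}\|_{L^2}^2+m^{-2}+q^{-3}\big).
\end{align*}
Since $\|D_l\|_{L^2}^2\le2\sum_{i\le l}\|U_i\|_{L^2}^2+2q\sum_{i\le l}\|V_i\|_{L^2}^2$, the result follows from Gronwall's inequality.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{limit.prop}
Under the assumptions of Theorem \ref{main.thm}, let $K$ be an admissible function. Then $\nu(K(X_m))$ and $\nu(K(X_{m-1}))$ converge weakly in probability to $\nu(K(x_1))$.
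\end{proposition}

\begin{proof}
Fix $q$. Let $(g,g')$ be a centered Gaussian vector in $\C^2$ with the same real covariance as $(\xi_{ab},\xi_{ba})$. Let $\Gamma_l$ have independent off-diagonal pairs distributed as $(qN)^{-1/2}(g,g')$, and zero diagonal.

The block lengths tend to infinity. By the Lindeberg central limit theorem and the convergence of second moments, each off-diagonal pair of $\sqrt{qN}\,S_l$ converges to $(g,g')$ in the quadratic Wasserstein distance. The convergence is uniform in the position of the pair, since otherwise some sequence of positions would violate it. Couple $S_l$ and $\Gamma_l$ optimally, independently for each pair. Then $\E[(S_l-\Gamma_l)(S_l-\Gamma_l)^*]$ is diagonal and its entries tend to zero uniformly. Lemma \ref{compare.lem} gives
\begin{equation}\label{coarseClose}
\limsup_{N\to\infty}\|X_m-Z_q\|_{L^2}^2\le C/q .
\end{equation}
By Lemma \ref{window.lem}, the same bound holds for $X_{m-1}$.

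By Point 2 of Definition \ref{noise.def}, the variables $g_\pm=(g\pm g')/2$ are uncorrelated as vectors in $\R^2$, and hence independent. Thus $\Gamma_l$ is a complex linear combination of two real symmetric and two real antisymmetric Gaussian matrices, all independent. After multiplying the antisymmetric ones by $i$, these are Hermitian Wigner matrices, apart from diagonals of vanishing norm.

Independent Wigner matrices are asymptotically free semicircular elements, and they are asymptotically free from deterministic matrices of bounded norm \cite[Theorem 5.4.5]{AGZ}. Since $\E|g_+|^2+\E|g_-|^2=1$ and $\E g_+^2-\E g_-^2=\rho$, the tuple $(X_0,\Gamma_1,\dots,\Gamma_q)$ converges in $\ast$-distribution, in probability, to $x_0$ and the increments $w_{l/q}-w_{(l-1)/q}$.

The norms of the $\Gamma_l$ are bounded with probability tending to one. By Point 2 of Definition \ref{admissible.def}, $K(Z_q)$ is then uniformly approximable by $\ast$-polynomials in this tuple. Hence $\nu(K(Z_q))\to\nu(K(z_q))$ in probability, where $z_q$ is obtained from (\ref{coarse}) using $x_0$ and the free increments. By Appendix \ref{free.app}, $\|z_q-x_1\|_2\to0$ as $q\to\infty$.

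Finally, for Lipschitz $f$ the map $a\mapsto\int f\,d\nu(K(a))$ is Lipschitz for $\|\cdot\|_2$. We conclude by letting $q\to\infty$ in (\ref{coarseClose}).
\end{proof}

\section{Counting small singular values}\label{count.sec}

In this section and the next, we fix $\lambda$ for which (\ref{nondeg}) holds.

\subsection{The additive estimate}

\begin{lemma}\label{additiveCount.lem}
Let $\Xi$ be a noise matrix. For every $M\in M_N(\C)$ and $t>0$,
\[
\E\,\cN(M+\Xi/\sqrt N,t)\le C(Nt+\sqrt N),
\]
where $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $x$ consist of the off-diagonal entries in one row of $\Xi$. We first claim that for any fixed vector $u$ and orthogonal projection $\Pi$ of rank at least $k$,
\begin{equation}\label{distance}
\Prob\{\|\Pi(x+u)\|^2\le k/16\}\le C/k .
\end{equation}
Choose $K$ so large that each event $\{|x_b|\le K\}$ has probability at least $1/2$ and, conditionally on it, $x_b$ has variance at least $1/2$. Let $\mathcal G=\{b:|x_b|\le K\}$ and $\theta=\sum_{b\in\mathcal G}\Pi_{bb}$. The mean of $\theta$ is at least half the rank of $\Pi$, and its variance is at most the rank. Thus $\theta\ge k/4$ except with probability $16/k$.

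Condition on $\mathcal G$ and on the entries outside it. Then $x+u=y+v$, where $v$ is fixed and $y$ is supported on $\mathcal G$ and has independent centered entries bounded by $2K$. The variable $\|\Pi(y+v)\|^2$ has mean at least $\theta/2+\|\Pi v\|^2$. Expanding the square and using $\sum_{b'}|\Pi_{bb'}|^2=\Pi_{bb}$, we see that its variance is at most $C(\theta+\|\Pi v\|^2)$. Chebyshev's inequality gives (\ref{distance}).

Now let $T=M+\Xi/\sqrt N$ and $k=\lceil Nt+\sqrt N\rceil$. We may assume that $k<N$. For $a\le N-k$, let $d_a$ be the distance from row $a$ of $T$ to the span of the other rows among the first $N-k$. Deleting the $a$th coordinate can only decrease this distance. After the deletion, the span has codimension at least $k$ and is independent of row $a$. By (\ref{distance}), $d_a^2>k/(16N)$ except with probability $C/k$.

Let $T'$ consist of the rows $a\le N-k$ that satisfy this inequality. By the negative second moment identity \cite[Lemma A.4]{TV}, the inverse squares of the singular values of $T'$ have the same sum as the inverse squares of the distances from each of its rows to the span of the others. This sum is at most $16N^2/k$. Therefore $\cN(T',t)\le16N^2t^2/k$. Deleting a row lowers the count by at most one, so
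\[
\E\,\cN(T,t)\le k+CN/k+16N^2t^2/k\le C(Nt+\sqrt N).\qedhere
\]
\end{proof}

\subsection{The estimate for the recursion}

We apply (\ref{window}) to the last $r$ steps, so that $l=m-r$ and $\delta=r/m$. This gives
\begin{equation}\label{split}
X_m-\lambda=T_0+R,\qquad T_0=PS+Q,
\end{equation}
where
\[
P=F(X_l),\qquad Q=X_l+\delta H(X_l)-\lambda,\qquad \E\|R\|_{\HS}^2\le CN\delta^2 ,
\]
and $R=0$ if $r=1$. The pair $(P,Q)$ is independent of $S$. If $\delta\le c_\lambda$, then
\begin{equation}\label{PQ}
\|P^*y\|+\|Q^*y\|\ge c_\lambda\|y\|,\qquad y\in\C^N.
\end{equation}

\begin{proposition}\label{count.prop}
There is $\eta_0>0$ such that for all $0<\eta\le\eta_0$,
\[
\E\,\cN(X_m-\lambda,\eta)\le C(N\eta^{1/8}+\sqrt N).
\]
\end{proposition}

\begin{proof}
Take $r=\lceil\eta m\rceil$. Then $\delta\ge\eta$, and either $R=0$ or $\delta\le2\eta$. Also $\delta\le c_\lambda$ if $\eta_0$ is small and $N$ is large. Put $\eta'=\eta^{3/4}$ and $\Lambda=\eta^{-1/8}$. The expected number of singular values of $R$ exceeding $\eta'$ is at most $CN\eta^2/\eta'^2=CN\eta^{1/2}$. By the min-max principle, it suffices to bound $\E\,\cN(T_0,2\eta')$.

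Condition on $P$ and $Q$. We may assume that $P$ is invertible, at the cost of halving $c_\lambda$ in (\ref{PQ}). Indeed, $\cN(\cdot,2\eta')$ is lower semicontinuous, so we can perturb $P$ and apply Fatou's lemma.

There is a subspace of dimension $\cN(T_0,2\eta')$ on which $\|T_0^*y\|\le2\eta'\|y\|$. Write $y'=P^*y$. By passing to a further subspace of codimension at most $\|S\|_{\HS}^2/\Lambda^2$, we can arrange that $\|S^*y'\|\le\Lambda\|y'\|$. Since $Q^*y=T_0^*y-S^*y'$, the inequality (\ref{PQ}) then gives $\|y\|\le C\Lambda\|y'\|$, provided $\eta_0$ is small. Hence
\[
\|(S+P^{-1}Q)^*y'\|=\|T_0^*y\|\le C\Lambda\eta'\|y'\| .
\]
It follows that
\[
\cN(T_0,2\eta')\le\|S\|_{\HS}^2/\Lambda^2+\cN(S+P^{-1}Q,\,2C\Lambda\eta').
\]
The first term has expectation at most $CN\eta^{1/4}$. By Lemma \ref{group.lem}, $S$ is $\sqrt{\delta/N}$ times a noise matrix. We bound the second term by Lemma \ref{additiveCount.lem}, using $\Lambda\eta'/\sqrt\delta\le\eta^{1/8}$.
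\end{proof}

\section{The smallest singular value}\label{smallest.sec}

\subsection{Outline}

When $P$ is invertible, $T_0^{-1}P=(S+P^{-1}Q)^{-1}$. We therefore need to invert a noise matrix plus a shift $M$ proportional to $P^{-1}Q$. The shift can be arbitrarily large, both because $P$ may be nearly singular and because the steps may be very small.

If $m$ is bounded by a power of $N$, we use only the last step. A positive fraction of the singular values of $M$ are then polynomially bounded, and Proposition \ref{oneStep.prop} shows that this is enough. If $m$ is larger, we use a sum of many steps. Proposition \ref{manySteps.prop} then applies with no assumption on $M$.

\subsection{Anti-concentration}

\begin{lemma}\label{anti.lem}
There is $\kappa>0$ with the following properties. Let $(\xi_i,\xi_i')$ be finitely many independent pairs, each distributed as a pair $(\xi_{ab},\xi_{ba})$, $a\ne b$, from a noise matrix. Let $t>0$, and let all coefficients below be deterministic complex numbers.
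\begin{enumerate}
\item If $\max(|\alpha|,|\beta|)\ge t$, then $\Prob\{|p_0+\alpha\xi_i+\beta\xi'_i|\le\kappa t\}\le1-\kappa$.
\item Let $p=p_0+\sum_i(\alpha_i\xi_i+\beta_i\xi'_i)$. If $\max(|\alpha_i|,|\beta_i|)\ge t$ for at least $n$ indices $i$, then $\Prob\{|p|\le\kappa t\}\le Cn^{-1/2}$. The same holds for linear forms in independent diagonal entries.
\item Let $p$ be an affine function plus $\sum_{i,l}A_{il}\xi_i\xi'_l$. Suppose there is a set $J$ of at least $n$ indices such that for each $i\in J$ there are at least $n$ indices $l\notin J$ with $|A_{il}|\ge t$. Then $\Prob\{|p|\le\kappa^2t/4\}\le Cn^{-1/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|\alpha|^2+|\beta|^2=1$, then $\alpha\xi_i+\beta\xi_i'$ has variance at least $1-|\omega'|>0$. These variables are uniformly square integrable, so they cannot be arbitrarily close to constants in probability. This proves Point 1, and the same argument applies to diagonal entries.

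For each of the $n$ summands in Point 2, either the real or the imaginary part gives probability at most $1-\kappa/2$ to every interval of length $\kappa t$. At least half of the summands share the same alternative. The Kolmogorov--Rogozin inequality \cite{Rogozin} says that a sum of $n/2$ independent real variables with this property gives probability at most $C(\kappa n)^{-1/2}$ to every interval of length $2\kappa t$. This proves Point 2.

For Point 3, let $u$ denote the pairs indexed by $J$ and $v$ the remaining pairs, and let $\tilde u,\tilde v$ be independent copies. Two applications of the Cauchy--Schwarz inequality show that $\Prob\{|p|\le\kappa^2t/4\}^4$ is at most the probability that $|p|\le\kappa^2t/4$ at all four points $(u,v)$, $(\tilde u,v)$, $(u,\tilde v)$, $(\tilde u,\tilde v)$. In that event the alternating sum of the four values has modulus at most $\kappa^2t$. Writing $(d_i,d_i')$ for the difference between a pair and its copy, this sum is
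\[
\sum_{i\in J}(\alpha_id_i+\beta_id_i'),\qquad \alpha_i=\sum_{l\notin J}A_{il}d'_l,\quad\beta_i=\sum_{l\notin J}A_{li}d_l .
\]
Point 2 applies to the differences, by conditioning on the copies. Thus $|\alpha_i|>\kappa t$ except with probability $Cn^{-1/2}$. By Markov's inequality, this holds for at least half of the $i\in J$, except with probability $2Cn^{-1/2}$. We condition on $v$ and $\tilde v$ and apply Point 2 once more. The alternating sum then exceeds $\kappa^2t$ in modulus, except with probability $Cn^{-1/2}$.
\end{proof}

\subsection{One step}

\begin{proposition}\label{oneStep.prop}
Fix $c_0>0$ and $C_0\ge2$. There is $C_1$ with the following property. If $\Xi$ is a noise matrix and $M$ has at least $c_0N$ singular values not exceeding $N^{C_0}$, then $T=M+\Xi$ satisfies
\[
\Prob\{\det T\ne0\text{ and }\|T^{-1}\|>N^{C_1}\}\to0,
\]
uniformly in $M$.
\end{proposition}

Put $n=\lfloor N/\log^2N\rfloor$ and $\theta=N^{-C_0-5}$. Call a vector $g$ \textbf{spread} if more than $n$ of its coordinates have modulus at least $\theta\|g\|$. Let $\mathcal E$ be the event that $\|\Xi\|_{\HS}\le N^2$ and that a vector $g$ is spread whenever $Tg$ or $T^{\mathsf T}g$ has at most two nonzero coordinates.

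\begin{lemma}\label{spread.lem}
We have $\Prob(\mathcal E)\to1$, uniformly in $M$.
\end{lemma}

\begin{proof}
The bound on $\|\Xi\|_{\HS}$ follows from Markov's inequality. Since $T^{\mathsf T}$ satisfies the same assumptions as $T$, it suffices to treat $T$. There is an orthogonal projection $\Pi$ of rank at least $c_0N$ with $\|\Pi M\|\le N^{C_0}$. Thus $\|\Pi T\|\le2N^{C_0}$ when $\|\Xi\|_{\HS}\le N^2$.

Suppose that $g$ is a unit vector that is not spread and $Tg\in\operatorname{span}(e_a,e_b)$. For some set $J$ of $n$ indices, $g$ is within $2\theta\sqrt N$ of a point $h$ in a fixed $\theta\sqrt N$-net of the unit ball of $\C^J$. Then $\|h\|\ge1/2$, and $\Xi h$ is within $4N^{-9/2}$ of the affine space
\[
-Mh+\ker\Pi+\operatorname{span}(e_a,e_b).
\]
There are $\exp(O(N/\log N))$ choices for $(a,b,J,h)$. It therefore suffices to show that for each fixed choice, this last event has probability at most $e^{-cN}$.

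Let $v$ be the restriction of $\Xi h$ to the coordinates outside $J$. Its coordinates are independent. Some coordinate of $h$ has modulus at least $1/(2\sqrt N)$. By Point 1 of Lemma \ref{anti.lem}, each $v_i$ therefore lies in any given disk of radius $\kappa/(2\sqrt N)$ with probability at most $1-\kappa$.

On the event in question, $v$ is within $4N^{-9/2}$ of a fixed affine space of codimension $k\ge c_0N-n-2$. Choose a $k\times k$ minor of largest modulus in a system of equations for this space. By Cramer's rule, the system can be rewritten as
\[
v_i+\sum_{l\notin J'}c_{il}v_l=w_i,\qquad i\in J',
\]
with $|J'|=k$ and $|c_{il}|\le1$. So each $v_i$ with $i\in J'$ must be within $4N^{-4}$ of a number determined by the coordinates outside $J'$. This has probability at most $(1-\kappa)^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oneStep.prop}]
Let $p=\det T$, let $G=T^{-1}$ when $p\neq0$, and put $\Lambda=\theta^{-3}N^6$. We claim that for each $a$,
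\begin{equation}\label{column}
\Prob\big(\mathcal E\cap\{p\ne0,\ \|Ge_a\|>\Lambda\}\big)\le Cn^{-1/8}.
\end{equation}
Assume this for the moment. Suppose that $\mathcal E$ holds, $p\ne0$, and $\|G\|>\sqrt N\Lambda/\theta$. Then some row of $G$ has norm greater than $\Lambda/\theta$. That row is spread, so more than $n$ columns of $G$ have norm greater than $\Lambda$. By (\ref{column}) and Markov's inequality, this has probability at most $CNn^{-9/8}$, which tends to zero. The proposition follows.

To prove (\ref{column}), condition on all entries except the pairs $(\xi_b,\xi'_b)=(\xi_{ab},\xi_{ba})$ with $b\ne a$. Expansion along row and column $a$ gives
\[
p=p_{\mathrm{aff}}+\sum_{b,l\ne a}A_{bl}\xi_b\xi'_l,\qquad p_{\mathrm{aff}}=p_0+\sum_{b\ne a}(\alpha_b\xi_b+\beta_b\xi'_b).
\]
Here $-A$ is the adjugate of the matrix obtained from $T$ by deleting row and column $a$. All the coefficients are fixed by the conditioning. Let $\gamma=\max|A_{bl}|$.

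\emph{The quadratic part.} Extend a column of $A$ by a zero in position $a$. Its image under $T$ has at most two nonzero coordinates, and the same holds for rows and $T^{\mathsf T}$. On $\mathcal E$, then, all rows and columns of $A$ are spread. If $\gamma>0$, start from a largest entry of $A$. Its column shows that more than $n$ rows have norm at least $\theta\gamma$, and each of those rows has more than $n$ entries of modulus at least $\theta^2\gamma$.

This last property of $A$ is fixed by the conditioning. When it holds, Point 3 of Lemma \ref{anti.lem} applies, with $J$ consisting of $\lfloor n/2\rfloor$ of these rows. Hence, outside a subset of $\mathcal E$ of probability at most $Cn^{-1/8}$,
\begin{equation}\label{gammaBound}
\gamma\le C\theta^{-2}|p| .
\end{equation}

\emph{The linear part.} Let $t$ be the $n$th largest of the numbers $|\alpha_b|$. Suppose that the event in (\ref{column}) and the bound (\ref{gammaBound}) both hold. By Cramer's rule,
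\[
pG_{ba}=\frac{\partial p}{\partial\xi_b}=\alpha_b+\sum_lA_{bl}\xi'_l,\qquad b\ne a .
\]
The vector $Ge_a$ is spread, so $|G_{ba}|\ge\theta\Lambda$ for at least $n$ indices $b\ne a$. Using $\|\Xi\|_{\HS}\le N^2$, we obtain
\[
t\ge\theta\Lambda|p|-\gamma N^3\ge\tfrac12\theta^{-2}N^6|p|>0,\qquad
|p_{\mathrm{aff}}|\le|p|+\gamma N^5\le C\theta^{-2}N^5|p| .
\]
Thus $t>0$ and $|p_{\mathrm{aff}}|\le\kappa t$. Since $t$ is fixed by the conditioning, Point 2 of Lemma \ref{anti.lem} bounds the probability of this event by $Cn^{-1/2}$. This proves (\ref{column}).
\end{proof}

\subsection{Many steps}

\begin{proposition}\label{manySteps.prop}
Let $\Xi_1,\dots,\Xi_n$ be independent noise matrices, with $n=N^{20}$. For every $M\in M_N(\C)$, the matrix $T=M+\Xi_1+\dots+\Xi_n$ satisfies
\[
\Prob\{\det T\ne0\text{ and }\|T^{-1}\|>N^{62}\}\le CN^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $p=\det T$ and $G=T^{-1}$. By a union bound, it suffices to show that each entry of $G$ has modulus at most $Cn^3$ when $p\neq0$, except with probability $Cn^{-1/8}$.

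For a diagonal entry, condition on everything except the variables $\xi^j_{aa}$. Then $p=p_0+\alpha\sum_j\xi^j_{aa}$ and $G_{aa}=\alpha/p$. Point 2 of Lemma \ref{anti.lem} gives $|G_{aa}|\le1/\kappa$, except with probability $Cn^{-1/2}$.

For $a\ne b$, condition on everything except the pairs $(\xi^j_{ab},\xi^j_{ba})$. Put $y=\sum_j\xi^j_{ab}$ and $y'=\sum_j\xi^j_{ba}$. Then
\[
p=p_0+\alpha y+\beta y'+\gamma yy',\qquad G_{ba}=(\alpha+\gamma y')/p .
\]
Except with probability $2/n$, we have $|y|,|y'|\le n$. We may assume that $\alpha$ and $\gamma$ are not both zero.

If $|\alpha|\le n^3|\gamma|$, apply Point 3 of Lemma \ref{anti.lem} with $J$ the first half of the steps. It gives $|p|>\kappa^2|\gamma|/4$, except with probability $Cn^{-1/8}$, and then $|G_{ba}|\le Cn^3$.

If $|\alpha|>n^3|\gamma|$, then $|\gamma yy'|\le|\alpha|/n$. Point 2 gives $|p|\ge\kappa|\alpha|/2$, except with probability $Cn^{-1/2}$, and then $|G_{ba}|\le4/\kappa$.
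\end{proof}

\subsection{The estimate for the recursion}

\begin{proposition}\label{smallest.prop}
Under the assumptions of Theorem \ref{main.thm}, there is $C_2$ such that for almost every $\lambda$, with probability tending to one, $X_m-\lambda$ is invertible and
\[
\|(X_m-\lambda)^{-1}\|\le N^{C_2}.
\]
If $m\ge N^{200}$ for all $N$, we may take $C_2=166$.
\end{proposition}

\begin{proof}
We use the decomposition (\ref{split}), taking $r=1$ if $m<N^{200}$, and $r=kN^{20}$ with $k=\lfloor m/N^{200}\rfloor$ otherwise. In both cases $\delta\to0$, so (\ref{PQ}) holds.

The matrix $T_0+\lambda$ does not depend on $\lambda$, and only countably many numbers can be eigenvalues of it with positive probability. So for almost every $\lambda$, the matrix $T_0$ is almost surely invertible for all $N$. By Lemma \ref{window.lem} and Markov's inequality, with probability tending to one,
\[
\|P\|,\ \|Q\|,\ \|S\|\le N,\qquad\|R\|\le N\delta .
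\]

Put $G=T_0^{-1}P$, so that $T_0^{-1}Q=I-GS$. By (\ref{PQ}), the $N\times2N$ matrix $(P\ \ Q)$ has a right inverse of bounded norm. Therefore
\begin{equation}\label{TfromG}
\|T_0^{-1}\|\le C(1+N\|G\|).
\end{equation}
To bound $G$, we condition on $P$ and $Q$. The conditions $\det T_0\ne0$ and $\|G\|>\Lambda$ are open in $P$, for any $\Lambda$. By Fatou's lemma, we may therefore perturb $P$ and assume that it is invertible. Then $G=(S+P^{-1}Q)^{-1}$.

Suppose first that $m<N^{200}$. Then $R=0$ and
\[
G=\sqrt{mN}\,(\Xi_m+M)^{-1},\qquad M=\sqrt{mN}\,P^{-1}Q .
\]
Since $F(x_1)\ne0$, Proposition \ref{limit.prop} gives $c_0>0$ such that, with probability tending to one, $P=F(X_{m-1})$ has at least $c_0N$ singular values greater than $c_0$. In that case $M$ has at least $c_0N$ singular values not exceeding $N^{102}$. Proposition \ref{oneStep.prop} and (\ref{TfromG}) give the result.

Suppose next that $m\ge N^{200}$. Divide the last $r$ steps into $N^{20}$ groups of $k$ steps each. By Lemma \ref{group.lem}, $S$ is $\sqrt{k/(mN)}$ times a sum of $N^{20}$ independent noise matrices. Since $m/k\le2N^{200}$, Proposition \ref{manySteps.prop} gives $\|G\|\le N^{163}$ with probability tending to one. Then $\|T_0^{-1}\|\le N^{165}$ by (\ref{TfromG}). On the other hand, $\delta\le N^{-180}$, so $\|R\|\le N^{-179}$. Hence $T_0+R$ is invertible, with inverse of norm at most $N^{166}$.
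\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Fix $\lambda$ for which Propositions \ref{count.prop} and \ref{smallest.prop} apply, and put $\nu_N=\nu(X_m-\lambda)$. By Proposition \ref{limit.prop}, $\nu_N\to\nu(x_1-\lambda)$ weakly in probability. By Lemma \ref{window.lem}, $\E\int t^2\,d\nu_N\le C$, which controls the logarithm near infinity.

With probability tending to one, $\nu_N$ has no mass below $N^{-C_2}$. On that event, for fixed $\eta\le\min(\eta_0,1/2)$, integration by parts gives
\[
\int_{[0,\eta)}|\log t|\,d\nu_N(t)\le|\log\eta|\,\nu_N([0,\eta))+\int_{N^{-C_2}}^{\eta}\nu_N([0,t))\,\frac{dt}t .
\]
By Proposition \ref{count.prop}, the right-hand side has expectation at most
\[
C\eta^{1/8}|\log\eta|+CN^{-1/2}\log N .
\]
This tends to zero if we let $N\to\infty$ and then $\eta\to0$. The logarithm is thus uniformly integrable in probability, and Lemma \ref{girko.lem} applies.
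\end{proof}

\begin{proof}[Proof of Theorem \ref{product.thm}]
Take $F(x)=i\sqrt s\,x$ and $H(x)=-\frac12(s-\tau)x$. This pair is nondegenerate, and $X_m$ is the product (\ref{product}). The process $\sqrt s\,w_r$ satisfies $\tr[(\sqrt s\,w_1)^2]=s\rho=s-\tau$, so it is the Brownian motion $w_{s,\tau}(r)$ of \cite{HH}. Equation (\ref{fsde}) is then the equation that defines $b_{s,\tau}(r)$ in \cite[Section 2.1]{HH}, and $x_1=x_0b_{s,\tau}$. The free It\^o rules give $\|x_1\|_2^2=e^{\operatorname{Re}\tau}\|x_0\|_2^2>0$. Hence $F(x_1)\ne0$ and Theorem \ref{main.thm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diffusion.cor}]
If $Y_j=W(j/m)-W((j-1)/m)$, then (\ref{recursion}) is the Euler scheme for the diffusion. For fixed $N$ it converges in probability to $X(1)$ as $m\to\infty$, and eigenvalues depend continuously on the matrix. Choose $m(N)\geq N$ so large that the L\'evy--Prokhorov distance between $\mu(X_m)$ and $\mu(X(1))$ tends to zero in probability, and apply Theorem \ref{main.thm}.

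Brownian motion in $GL(N;\R)$ solves the Stratonovich equation $dB=B\circ dW$ with $B(0)=I$, where $W$ has independent real entries of variance $r/N$ at time $r$. The It\^o correction is $B\,dr/(2N)$. So $B(s)$ has the law of $e^{s/(2N)}X(1)$, with $F(x)=\sqrt s\,x$, $H=0$, and $\rho=0$. When $\rho=0$, the processes $w$ and $iw$ have the same $\ast$-distribution, so $x_1$ has the $\ast$-distribution of $b_{s,s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dependent.thm}]
We use the following bound of Zhai \cite[Theorem 1.1]{Zhai}. The normalized sum of $r$ i.i.d.\ centered vectors in $\R^d$ of norm at most $\beta$ is within $5\sqrt d\,\beta(1+\log r)/\sqrt r$ of the Gaussian vector with the same covariance, in quadratic Wasserstein distance.

Take $q=N^{400}$, and let the $\sqrt{qN}\,\Gamma_l$ be Gaussian noise matrices with the covariance of $\Xi_1$. We apply Zhai's bound to each block, with $d=2N^2$ and $\beta=N^K$. If $C(K)$ is large, it lets us couple $S_l$ and $\Gamma_l$ so that $\E\|S_l-\Gamma_l\|_{\HS}^2\le N^{-800}$. Lemma \ref{compare.lem} then gives $\|X_m-Z_q\|_{L^2}\le CN^{-200}$. Thus $\|X_m-Z_q\|\le N^{-190}$ with probability tending to one.

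The matrix $Z_q$ is covered by Theorem \ref{main.thm}. By Proposition \ref{smallest.prop}, for almost every $\lambda$, its shift $Z_q-\lambda$ has no singular value below $N^{-166}$, with probability tending to one. Corresponding singular values of $X_m-\lambda$ and $Z_q-\lambda$ then have ratio $1+O(N^{-24})$. The hypotheses of Lemma \ref{girko.lem}, which we have verified for $Z_q$, therefore hold for $X_m$.
\end{proof}

\appendix

\section{The free equation and its Euler scheme}\label{free.app}

We record the standard facts about (\ref{fsde}) used above. For a bounded adapted process $a_r$, the free It\^o isometry and the inequality of Biane and Speicher \cite[Theorem 3.2.1]{BS} give
\[
\Big\|\int_0^ra_u\,dw_u\Big\|_2^2=\int_0^r\|a_u\|_2^2\,du,\qquad
\Big\|\int_0^ra_u\,dw_u\Big\|^2\le C\int_0^r\|a_u\|^2\,du .
\]
By the second estimate, the linear growth of $F$ and $H$, and Gronwall's inequality, the Picard iterates for (\ref{fsde}) are uniformly bounded in operator norm on $[0,1]$. By the first estimate and the Lipschitz condition, they are Cauchy for $\|\cdot\|_2$, uniformly on $[0,1]$. Closed operator-norm balls are complete for $\|\cdot\|_2$, so the limit is a bounded solution. Uniqueness follows from the isometry and Gronwall's inequality.

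The isometry also gives $\|x_r-x_u\|_2^2\le C|r-u|$, and hence the analog of (\ref{window}) for $x_r$. The proof of Lemma \ref{compare.lem} then applies with $S_l=\Gamma_l=w_{l/q}-w_{(l-1)/q}$ and $\delta_l=1/q$. It shows that the free Euler scheme satisfies $\|z_q-x_1\|_2^2\le C/q$.

\end{document}
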